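\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\bN{\mathbb N}\def\bZ{\mathbb Z}\def\bR{\mathbb R}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bp{\mathbf p}\def\bt{\mathbf t}
\def\bv{\mathbf v}\def\bx{\mathbf x}\def\by{\mathbf y}\def\bzero{\mathbf 0}
\def\bxi{{\boldsymbol\xi}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cI{\mathcal I}\def\cM{\mathcal M}\def\cU{\mathcal U}
\def\eps{\varepsilon}\def\del{\delta}\def\lam{\lambda}\def\kap{\kappa}
\def\d{\,\mathrm d}\def\dl{\dim_{\ell^1}}
\def\le{\leqslant}\def\ge{\geqslant}

\title[Sharp Fourier thresholds]{Sharp Fourier thresholds for the theorems of Khinchin and Gallagher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

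\begin{abstract}
We determine how large the Fourier $\ell^1$ dimension of a measure on $[0,1]^k$ must be to guarantee the theorems of Khinchin and Gallagher. The thresholds are $k^2/(k+1)$ and $k-1/2$, respectively. For Gallagher's theorem we also find the exact condition on the factors of a product measure. When $k\ge2$, we allow inhomogeneous shifts and count simultaneous approximations asymptotically.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two classical zero--one laws}

Let $\lam$ be Lebesgue measure on $[0,1]^k$, and let $\|\cdot\|$ denote distance to the nearest integer. Given $\psi:\bN\to[0,1)$ and $\by\in\bR^k$, put
\begin{align*}
W_k(\psi,\by)&=\Big\{\bx\in[0,1]^k:\max_{j\le k}\|nx_j-y_j\|<\psi(n)\text{ for infinitely many }n\Big\},\\
W_k^\times(\psi,\by)&=\Big\{\bx\in[0,1]^k:\prod_{j\le k}\|nx_j-y_j\|<\psi(n)\text{ for infinitely many }n\Big\}.
\end{align*}
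We omit $\by$ when it is zero.

\begin{thm}[Khinchin \cite{Khi}, Gallagher \cite{Gal}]\label{classical}
Let $\psi$ be non-increasing.
\begin{enumerate}[(i)]
\item $\lam(W_k(\psi))$ is $0$ if $\sum_n\psi(n)^k$ converges, and $1$ otherwise.
\item $\lam(W_k^\times(\psi))$ is $0$ if $\sum_n\psi(n)(\log n)^{k-1}$ converges, and $1$ otherwise.
\end{enumerate}
\end{thm}

\subsection{Diophantine approximation for fractal measures}

Throughout, $\mu$ is a Borel probability measure on $[0,1]^k$. Following Chow and Yu \cite{CY}, we call it \emph{Khinchin} if it can replace $\lam$ in (i), and \emph{Gallagher} if it can replace $\lam$ in (ii). It is \emph{split} if it is a product $\mu_1\times\cdots\times\mu_k$ of probability measures on $[0,1]$. Writing
\[
\hat\mu(\bxi)=\int e^{-2\pi i\bxi\cdot\bx}\d\mu(\bx),\qquad
L(R)=\sum_{\bxi\in\bZ^k\cap[-R,R]^k}|\hat\mu(\bxi)|,
\]
the \emph{Fourier $\ell^1$ dimension} of $\mu$ is
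\[
\dl(\mu)=\sup\{s\ge0:L(R)\ll R^{k-s}\text{ for }R\ge1\}.
\]

\begin{thm}[Chow--Yu {\cite[Theorem 1.8]{CY}}]\label{CYthm}
Suppose $\dl(\mu)>(k^2+1)/(k+1)$. Then $\mu$ is Khinchin. It is also Gallagher, provided that it is split and each factor has Fourier $\ell^1$ dimension exceeding $k/(k+1)$.
\end{thm}

We prove the optimal form of this theorem.

\begin{thm}[Main theorem]\label{main}
Let $k\in\bN$. The measure $\mu$ is Khinchin if
\begin{equation}\label{K}
\dl(\mu)>\frac{k^2}{k+1}.
\end{equation}
It is Khinchin and Gallagher if
\begin{equation}\label{G}
\dl(\mu)>k-\frac12,
\end{equation}
and also if $\mu=\mu_1\times\cdots\times\mu_k$ is split with
\begin{equation}\label{S}
\sum_{j\le k}\frac1{\dl(\mu_j)}<k+1.
\end{equation}
\end{thm}

In the plane, for example, the Khinchin threshold drops from $5/3$ to $4/3$, and Gallagher's theorem holds above $3/2$ with no product structure. None of the three conditions can be relaxed, even to allow equality.

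\begin{thm}[Sharpness]\label{sharp}
Let $k\in\bN$.
\begin{enumerate}[(a)]
\item Each half of Khinchin's theorem, convergence and divergence, fails for some $\mu$ with $\dl(\mu)=k^2/(k+1)$.
\item Some $\mu$ with $\dl(\mu)=k-1/2$ is not Gallagher.
\item If $\kap_1,\dots,\kap_k\in(0,1]$ and $\sum_j1/\kap_j\ge k+1$, then some split measure with $\dl(\mu_j)\ge\kap_j$ for all $j$ is not Gallagher.
\end{enumerate}
\end{thm}

To illustrate \eqref{G}, take the natural measure on a missing-digit fractal in base $b$ that omits a fixed number of digits from $\{0,\dots,b-1\}^k$. This is usually not split. Its Fourier $\ell^1$ dimension tends to $k$ as $b\to\infty$, see \cite[Theorem A.1]{CY}, so it is Gallagher when $b$ is large.

\subsection{Related work}

The Fourier $\ell^1$ dimension entered the subject with Yu \cite{Yu}, who proved the convergence half of Khinchin's theorem when $k=1$ and $\dl(\mu)>1/2$; see also \cite{CVY}. On the line, Datta and Jana \cite{DJ} proved effective equidistribution of expanding horocycles when $\dl(\mu)>39/64$. Under the same condition they obtained the divergence half for self-similar measures on shifted missing-digit sets. Their threshold becomes $1/2$ under the Ramanujan--Petersson conjecture, and they observed that Kaufman's measures \cite{Kau} prevent any further reduction.

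Following Khalil and Luethi \cite{KL}, B\'enard, He and Zhang \cite{BHZ1,BHZ2} showed that all irreducible self-similar measures are Khinchin. Weighted versions for products of self-similar measures appear in \cite{AG,Zha}. These theorems need no assumption on dimension, but they rest on self-similarity. The measures in Theorem \ref{main} need have no such structure.

\subsection{More refined results}

Each of \eqref{G} and \eqref{S} implies \eqref{K}, see \S\ref{exponents}. Theorem \ref{main} is therefore contained in the next three statements, in which $\psi$ is non-increasing.

\begin{thm}[Convergence theory]\label{conv}
Let $k\in\bN$ and $\by\in\bR^k$.
\begin{enumerate}[(a)]
\item Assume \eqref{K}. If $\sum_n\psi(n)^k<\infty$, then $\mu(W_k(\psi,\by))=0$.
\item Assume \eqref{G} or \eqref{S}. If $\sum_n\psi(n)(\log n)^{k-1}<\infty$, then $\mu(W_k^\times(\psi,\by))=0$.
\end{enumerate}
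\end{thm}

Part (a) is due to Chow and Yu \cite[Theorem 1.12]{CY}, as is the case of (b) in which $\mu$ is split and every $\dl(\mu_j)$ exceeds $k/(k+1)$.

\begin{thm}[Divergence theory]\label{div}
Let $k\ge2$ and $\by\in\bR^k$, and assume \eqref{K}.
\begin{enumerate}[(a)]
\item If $\sum_n\psi(n)^k=\infty$, then $\mu(W_k(\psi,\by))=1$. If also $\psi\le1/2$, then for $\mu$-almost all $\bx$ we have, as $M\to\infty$,
\[
\#\Big\{n\le M:\max_{j\le k}\|nx_j-y_j\|<\psi(n)\Big\}\sim2^k\sum_{n\le M}\psi(n)^k.
\]
\item If $\sum_n\psi(n)(\log n)^{k-1}=\infty$, then $\mu(W_k^\times(\psi,\by))=1$.
\end{enumerate}
\end{thm}

For Lebesgue measure, the asymptotic formula is Schmidt's \cite{Sch}. The remaining dimension, in which Theorem \ref{CYthm} is vacuous, needs a separate argument.

\begin{thm}\label{line}
Let $k=1$ and $\dl(\mu)>1/2$. If $\sum_n\psi(n)=\infty$, then $\mu(W_1(\psi))=1$.
\end{thm}

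We do not prove an inhomogeneous version of Theorem \ref{line}. Nor do we claim that \eqref{K} is optimal for Theorem \ref{div}(b) taken on its own.

\subsection{Methods}

We use the Fourier-analytic framework of \cite{Yu,CY}, in which the variance is controlled by counting solutions to $n'\bt'-n\bt=\bxi$. There are two new ingredients for $k\ge2$. When $\bt$ and $\bt'$ are independent, we show that $\bt$ alone almost determines the solution. When they are parallel, there really are too many solutions. The excess comes from vectors $\bt$ whose coordinates share a large factor, and we remove these \emph{before} squaring, at a cost that is summable in $L^1(\mu)$.

For $k=1$, we show instead that good approximations rarely cluster. The earlier and later approximations are governed by two points on a circle, and we test their joint distribution against holomorphic peak functions, as in the classical proof of the F. and M. Riesz theorem. The resulting sums of Kloosterman sums involve only holomorphic cusp forms, so Deligne's bound applies.

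The counterexamples are lacunary infinite products, in the manner of Kaufman \cite{Kau}.

\subsection*{Organisation}

After the preliminaries in \S\ref{prep}, we estimate expectations in \S\ref{expect} and variances in \S\ref{variance}. We treat clustering on the line in \S\ref{cluster}. Theorems \ref{conv}, \ref{div} and \ref{line} are deduced in \S\ref{complete}, and Theorem \ref{sharp} is proved in \S\ref{examples}.

\subsection*{Notation}

We use the Vinogradov and Bachmann--Landau symbols, whose constants may depend on $k$, $\mu$ and any fixed data unless we say otherwise. We write $e(x)=e^{2\pi ix}$, $\hat f(\bxi)=\int f(\bx)e(-\bxi\cdot\bx)\d\bx$ and $\mu(f)=\int f\d\mu$. For periodic $f$, the Fourier integral is over $[0,1]^k$. The supremum norm is $|\cdot|$, and $\gcd(\bt)$ is the greatest common divisor of the coordinates of $\bt$. The \emph{divisor bound} is the estimate $d(n)\ll_\eps n^\eps$ for the number of divisors of $n$.

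\section{Preparation}\label{prep}

\subsection{Test functions}

Convolving $(1+u^2)^{-1}$ with a large multiple of $(\sin(\pi u)/(\pi u))^2$ produces a continuous function $\Omega$ with
\[
\frac2{1+u^2}\le\Omega(u)\ll\frac1{1+u^2},\qquad\operatorname{supp}\hat\Omega\subseteq[-1,1].
\]
For $T>0$, Poisson summation gives
\begin{equation}\label{Omega}
\Omega_T(s):=\sum_{a\in\bZ}\Omega(T(s-a))=\frac1T\sum_{|t|\le T}\hat\Omega(t/T)e(ts).
\end{equation}
This function is positive, and is at least $1$ when $\|s\|\le1/T$.

A \emph{test function} is a continuous function $w:\bR^k\to\bR$ that is $O(\prod_j(1+u_j^2)^{-1})$ and has compactly supported Fourier transform. There are test functions
\begin{equation}\label{sandwich}
w^-\le1_{(-1,1)^k}\le w^+
\end{equation}
whose integrals are arbitrarily close to $2^k$. Indeed, start with smooth, compactly supported functions having these properties. Functions with compactly supported Fourier transform are dense in the Schwartz space, so we can approximate each by a test function to within $\eps\prod_j\Omega(u_j)$. Then subtract or add $\eps\prod_j\Omega(u_j)$.

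\subsection{Exponents}\label{exponents}

As $k-1/2\ge k^2/(k+1)$, condition \eqref{G} implies \eqref{K}. So does \eqref{S}, because a split measure satisfies
\[
\dl(\mu)\ge\sum_j\dl(\mu_j)\ge k^2\Big(\sum_j\frac1{\dl(\mu_j)}\Big)^{-1}.
\]
Under \eqref{K}, we have $L(R)\ll R^\theta$ for some $\theta<k/(k+1)$. We may then fix $\eta\in(0,1/(10k^2))$ such that
\begin{equation}\label{eta}
L(N^{1+1/k+2\eta})\ll N^{1-8\eta}\qquad(N\ge1).
\end{equation}

\subsection{Boxes}

A \emph{box} is a tuple $B=(N,T_1,\dots,T_k)\in[1,\infty)^{k+1}$. We write
\[
P=P_B=T_1\cdots T_k,\qquad V=V_B=N/P,
\]
and use dashes for the parameters of a second box $B'$. Having fixed $\by$, let $\cE_B$ be the set of $\bx$ for which some positive integer $n\le N$ satisfies $\|nx_j-y_j\|\le1/T_j$ for all $j$.

\section{Expectation estimate}\label{expect}

\begin{lem}\label{first}
Assume \eqref{G} or \eqref{S}. Then there exists $\gamma>0$ such that $\mu(\cE_B)\ll V_B$ for all boxes with $P\le N^{1+\gamma}$. Under \eqref{K}, the same is true for boxes with $T_1=\cdots=T_k$.
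\end{lem}

\begin{proof}
By \eqref{Omega},
\[
\mu(\cE_B)\le\sum_{n\le N}\int\prod_j\Omega_{T_j}(nx_j-y_j)\d\mu(\bx)\ll\frac{N+\Sigma}P,
\]
where $\Sigma$ is the sum of $|\hat\mu(n\bt)|$ over $n\le N$ and $\bt\ne\bzero$ with $|t_j|\le T_j$. We must show that $\Sigma\ll N$. The divisor bound gives $\Sigma\ll_\eps N^\eps L(N\max_jT_j)$. Here $N\max_jT_j\le N^{2+\gamma}$ in general, and $N\max_jT_j\le N^{1+(1+\gamma)/k}$ when the $T_j$ are equal. For small $\gamma$, this settles the assertions under \eqref{G} and \eqref{K}.

Now assume \eqref{S}. Choose $\alpha_j>1/\dl(\mu_j)-1$ with $\gamma:=1-\sum_j\alpha_j>0$, and put
\[
A_j=N^{\alpha_j},\qquad\theta_j=\frac{\alpha_j}{1+\alpha_j},\qquad b_j(n)=\sum_{0<|t|\le T_j}|\hat\mu_j(nt)|.
\]
Then $1-\dl(\mu_j)<\theta_j<1/2$. We have $b_j(n)\le2T_j$ and, by the divisor bound,
\begin{equation}\label{bj}
\sum_{n\le N}b_j(n)\ll(NT_j)^{\theta_j}=A_j^{1-\theta_j}T_j^{\theta_j}.
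\end{equation}
Call $j$ \emph{long} if $T_j\ge A_j$. The right hand side of \eqref{bj} is at most $(A_jT_j)^{1/2}$ if $j$ is long, and at most $A_j$ otherwise. In both cases $b_j(n)\ll(A_jT_j)^{1/2}$.

As $\mu$ is split, $\Sigma$ is the sum over non-empty $I\subseteq\{1,\dots,k\}$ of $\sum_n\prod_{j\in I}b_j(n)$. If $I$ has no long index, then \eqref{bj} bounds this by $O(\prod_jA_j)=O(N)$. Otherwise, use \eqref{bj} for one long index and the pointwise bound for the others. This gives $O(\prod_j(A_jT_j)^{1/2})=O((N^{1-\gamma}P)^{1/2})=O(N)$.
\end{proof}

\section{Variance estimate}\label{variance}

In this section $k\ge2$, and we assume \eqref{K}. Fix $\by$, a test function $w$, and a smooth function $\omega:\bR\to[0,1]$ supported on $[1/2,2]$. Put $c=\int w\int\omega$.

A box is \emph{admissible} if $T_j\le N^{1/k+\eta}$ for all $j$. A family of boxes is \emph{sparse} if it has $O(1)$ members in each product of $k+1$ dyadic intervals $[2^i,2^{i+1})$. A sparse family of admissible boxes has $O(m^k)$ members with $2^{m-1}\le N<2^m$, so
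\begin{equation}\label{summable}
\sum_BN^{-\eps}<\infty\qquad(\eps>0).
\end{equation}

Define
\[
F_B(\bx)=\sum_n\omega(n/N)\sum_{\ba\in\bZ^k}w\big((T_j(nx_j-y_j-a_j))_{j\le k}\big).
\]
With $K_N(s)=\sum_n\omega(n/N)e(ns)$, Poisson summation yields
\begin{equation}\label{expansion}
F_B(\bx)=\frac1P\sum_{\bt\in\bZ^k}\hat w\Big(\frac{t_1}{T_1},\dots,\frac{t_k}{T_k}\Big)e(-\bt\cdot\by)K_N(\bt\cdot\bx).
\end{equation}
For some constant $C_w$, only vectors with $|t_j|\le C_wT_j$ for all $j$ contribute. Call such a vector \emph{good} for $B$ if
\[
t_1\cdots t_k\ne0,\qquad\gcd(\bt)\le N^\eta,
\]
and \emph{bad} if it is neither good nor zero. Let $G_B$ be the contribution of the good vectors to \eqref{expansion}, and put $\eps_B=N^{-\eta}(1+V_B)$.

\subsection{Removing the bad frequencies}

\begin{lem}\label{bad}
If $B$ is admissible, then $\mu(|F_B-cV_B-G_B|)\ll\eps_B$.
\end{lem}

\begin{proof}
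The zero vector contributes $cV+O(V/N)$. By Poisson summation, $|K_N(s)|\ll N\Omega_N(s)$, so \eqref{Omega} gives
\[
\int|K_N(\bt\cdot\bx)|\d\mu(\bx)\ll1+\sum_{1\le n\le N}|\hat\mu(n\bt)|.
\]
If there are $Z$ bad vectors then, by the divisor bound and \eqref{eta}, their contribution has $L^1(\mu)$ norm
\[
O\big((Z+N^{1-7\eta})/P\big)=O(Z/P+VN^{-7\eta}).
\]
Counting first the vectors with a zero coordinate, and then the others according to their greatest common divisor, we obtain
\[
\frac ZP\ll\frac1{\min_jT_j}+\sum_{g>N^\eta}g^{-k}\ll\frac{N^{(k-1)(1/k+\eta)}}P+N^{-\eta}\le\eps_B.
\]
Here we used $k\ge2$ and $\eta\le1/k^2$.
\end{proof}

\subsection{Counting solutions}

Given admissible boxes $B$ and $B'$, let $r(\bxi)$ count solutions to
\[
n'\bt'-n\bt=\bxi,\qquad N/2\le n\le2N,\qquad N'/2\le n'\le2N',
\]
with $\bt$ good for $B$ and $\bt'$ good for $B'$.

\begin{lem}\label{count}
If $N\le N'$ and $\bxi\ne\bzero$, then $r(\bxi)\ll(N')^{2\eta}(P+N)$.
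\end{lem}

\begin{proof}
All of the integers involved are bounded by a fixed power of $2N'$.

\emph{The full-rank case.} There are $O(P)$ choices of $\bt$ not parallel to $\bxi$. For each of them, some minor
\[
t_i\xi_j-t_j\xi_i=n'(t_it_j'-t_jt_i')
\]
is non-zero, so there are $O((N')^\eta)$ choices of $n'$. The congruence $n\bt\equiv-\bxi\pmod{n'}$ now determines $n$ modulo $n'/\gcd(n',\gcd(\bt))$. This modulus is at least $N^{1-\eta}/2$, leaving $O(N^\eta)$ choices of $n$. Finally, $\bt'$ is determined.

\emph{The partial-rank case.} At most $2N^\eta$ good vectors $\bt$ are parallel to $\bxi$, and there are $O(N)$ choices of $n$. Then $n'\bt'=\bxi+n\bt$ is a known non-zero vector, leaving $O((N')^\eta)$ choices of $(n',\bt')$.
\end{proof}

\begin{lem}\label{second}
Uniformly over finite subsets $\cB$ of a sparse family of admissible boxes,
\[
\int\Big|\sum_{B\in\cB}G_B\Big|^2\d\mu\ll\sum_{B\in\cB}V_B+\Big(\sum_{B\in\cB}\eps_B\Big)^2.
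\]
\end{lem}

\begin{proof}
We have
\[
\mu(G_B\overline{G_{B'}})\ll\frac1{PP'}\sum_\bxi r(\bxi)|\hat\mu(\bxi)|.
\]
Suppose $N\le N'$. Only $|\bxi|\ll(N')^{1+1/k+\eta}$ occur so, by Lemma \ref{count} and \eqref{eta}, the terms with $\bxi\ne\bzero$ contribute
\[
\ll\frac{(P+N)(N')^{1-6\eta}}{PP'}=(1+V)V'(N')^{-6\eta}\le\eps_B\eps_{B'}.
\]

If $n\bt=n'\bt'$, write $a=\gcd(\bt)$ and $a'=\gcd(\bt')$. Then $\bt=a\bv$, $\bt'=a'\bv$ and $na=n'a'$, where $\bv$ is an integer vector with no zero coordinate. Given $a$ and $a'$, there are $O(\prod_j\min\{T_j/a,T_j'/a'\})$ choices of $\bv$. As $na$ is a positive common multiple of $a$ and $a'$, there are $O(\gcd(a,a')\min\{N/a',N'/a\})$ choices of $(n,n')$. Writing $\rho(u)=\min\{u,1/u\}^{1/2}$, we deduce that
\[
\frac{r(\bzero)}{PP'}\ll(VV')^{1/2}\sum_{a,a'\ge1}\frac{\gcd(a,a')}{(aa')^{(k+1)/2}}\,
\rho\Big(\frac{aN}{a'N'}\Big)\prod_j\rho\Big(\frac{a'T_j}{aT_j'}\Big).
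\]
By sparseness, the product of the $k+1$ values of $\rho$ has sum $O(1)$ over $B'$, uniformly in $a,a',B$. The same holds with $B$ and $B'$ interchanged. Since $(VV')^{1/2}\le V+V'$ and
\[
\sum_{a,a'}\frac{\gcd(a,a')}{(aa')^{3/2}}\le\zeta(2)\zeta(3/2)^2,
\]
the terms with $\bxi=\bzero$ contribute $O(\sum_BV_B)$ altogether.
\end{proof}

\subsection{A law of large numbers}

\begin{thm}\label{LLN}
Let $B_1,B_2,\dots$ be a sparse sequence of admissible boxes, and suppose $\Psi_i:=\sum_{l\le i}V_{B_l}\to\infty$. Let $Z_1,Z_2,\dots$ be non-negative functions, and put $S_i=Z_1+\cdots+Z_i$. The following hold $\mu$-almost everywhere.
\begin{enumerate}[(a)]
\item If $Z_l\ge F_{B_l}$ for all $l$, then $\liminf S_i/\Psi_i\ge c$.
\item If $Z_l\le F_{B_l}$ for all $l$, then $\limsup S_i/\Psi_i\le c$.
\end{enumerate}
\end{thm}

\begin{proof}
Call a box \emph{heavy} if $V>N^{\eta/2}$, and \emph{light} otherwise. For a heavy box, Lemmas \ref{bad} and \ref{second} give $\mu(|F_B/V_B-c|)\ll N^{-\eta/4}$. By \eqref{summable}, almost everywhere $F_B/V_B\to c$ along the heavy boxes. These therefore contribute $o(\Psi_i)$ to
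\[
D_i:=\sum_{l\le i}(F_{B_l}-cV_{B_l}).
\]
Over the light boxes $\sum_B\eps_B$ converges so, by the same lemmas, their contribution to $D_i$ has $L^1(\mu)$ norm $O(1+\Psi_i^{1/2})$.

For each $j\in\bN$, take the first and last $i$, if any, with $j^4\le\Psi_i<(j+1)^4$. Let $\cI$ be the set of these indices. As $\sum_{i\in\cI}\Psi_i^{-1/2}<\infty$, we have $D_i=o(\Psi_i)$ along $\cI$, almost everywhere. This proves both assertions along $\cI$. They extend to all $i$, because $S_i$ is non-decreasing and $(j+1)^4/j^4\to1$.
\end{proof}

\section{Clustering on the line}\label{cluster}

In this section $k=1$ and $\dl(\mu)>1/2$, so that \eqref{eta} reads $L(Q^{2+2\eta})\ll Q^{1-8\eta}$. Let $\tau\in(0,1)$ be an absolute constant, to be chosen in Lemma \ref{middle}. Suppose we are given $\cM\subseteq\bN$ and numbers $\del_m\in[m^{-2},\tau]$ for $m\in\cM$. Put
\[
Q_m=2^m,\qquad\beta_m=\del_m/Q_m^2.
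\]
Let $\cA_m$ be the set of $x$ for which there is a reduced fraction $p/q$ with
\begin{equation}\label{hit}
Q_m/2<q\le Q_m,\qquad\beta_m/2<x-p/q<\beta_m.
\end{equation}
Such a fraction is unique, since $\beta_m<Q_m^{-2}$. Throughout, $m\in\cM$ is sufficiently large in terms of $\mu$, and we abbreviate $Q=Q_m$ and $\del=\del_m$.

\subsection{Single scales and distant scales}

We majorise the indicator function of $\cA_m$ by
\[
U_m(x)=\sum_{q\ge1}\min\{1,(Q/q)^8\}\sum_{p\in\bZ}\Omega\Big(\frac{x-p/q}{\beta_m}\Big).
\]

\begin{lem}\label{single}
With absolute implied constants,
\[
\del_m\ll\mu(\cA_m)\le\mu(U_m)\ll\del_m,\qquad
\mu(\cA_m\cap\cA_{m'})\ll\del_m\del_{m'}\quad(m'\ge m/\eta).
\]
\end{lem}

\begin{proof}
We have $\hat U_m(\xi)=\beta_m\hat\Omega(\beta_m\xi)\sum_{q\mid\xi}q\min\{1,(Q/q)^8\}$. Thus $U_m$ is a trigonometric polynomial of degree $O(m^2Q^2)$, with mean $\asymp\del$ and other coefficients $O(\del\,d(|\xi|)/Q)$. By \eqref{eta}, the non-zero frequencies contribute $O_\mu(\del Q^{-7\eta})=o(\del)$ to $\mu(U_m)$.

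Take $w^-$ as in \eqref{sandwich}, with integral at least $1$. The function
\[
\sum_{Q/2<q\le Q}\ \sum_{\gcd(p,q)=1}w^-\Big(\frac{4(x-p/q)}{\beta_m}-3\Big)
\]
minorises the indicator function of $\cA_m$. Its degree, mean and coefficients obey the same estimates as those of $U_m$, because Ramanujan sums satisfy $\sum_{q\le Q}|c_q(\xi)|\le\sum_{q\le Q}\gcd(q,\xi)\le Q\,d(|\xi|)$. Hence $\mu(\cA_m)\gg\del$.

Finally, if $m'\ge m/\eta$ then $U_m$ has degree at most $Q_{m'}$, and $\sum_\xi|\hat U_m(\xi)|\ll Q_m^2$. Expanding $U_{m'}$ gives
\[
\mu(U_mU_{m'})=\hat U_{m'}(0)\mu(U_m)+O_\mu(Q_m^2\del_{m'}Q_{m'}^{-7\eta}).
\]
The error is $O_\mu(\del_{m'}Q_m^{-5})=o(\del_m\del_{m'})$.
\end{proof}

\subsection{Sums of Kloosterman sums}

Let $S(h,\xi;q)$ be the sum of $e((h\bar p+\xi p)/q)$ over reduced residues $p$ modulo $q$, where $p\bar p\equiv1\pmod q$. The next lemma uses the classical device of combining a Neumann series with the Petersson formula; compare \cite[Chapter 16]{IK}.

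\begin{lem}\label{Kloos}
Let $\phi$ be an odd entire function, bounded on $\bR$, such that $\phi'(0)=0$ and $\phi(t)e^{-|t|}$ is bounded on $\mathbb C$. Then, for $h,\xi\in\bN$,
\[
\sum_{q\ge1}\frac{S(h,\xi;q)}q\,\phi\Big(\frac{4\pi\sqrt{h\xi}}q\Big)\ll d(h)d(\xi)\int_\bR(1+t^2)|\phi(t)|\d t,
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
Let $\Sigma_\ell(h,\xi)$ be the left hand side with the Bessel function $J_\ell$ in place of $\phi$. For odd $\ell\ge3$, the Petersson formula \cite[Chapter 14]{IK} states that
\[
1_{h=\xi}+2\pi i^{-\ell-1}\Sigma_\ell(h,\xi)=\sum_f\omega_f\lam_f(h)\lam_f(\xi).
\]
Here $f$ runs over the normalised holomorphic Hecke cusp forms of weight $\ell+1$ for $\mathrm{SL}_2(\bZ)$, and the weights $\omega_f$ are positive. Deligne's theorem \cite{Del} gives $|\lam_f(n)|\le d(n)$. Taking $h=\xi=1$ and using $|J_\ell(t)|\le|t/2|^\ell/\ell!$ shows that $\sum_f\omega_f\ll1$. Therefore
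\begin{equation}\label{Pet}
\Sigma_\ell(h,\xi)\ll d(h)d(\xi)\qquad(\ell\ge3\text{ odd}).
\end{equation}

We may assume that $E:=\int(1+t^2)|\phi(t)|\d t$ is finite. By the Paley--Wiener theorem, $\phi(t)=\int b(u)e^{itu}\d u$, where $b\in C^2(\bR)$ is odd and supported on $[-1,1]$, with $b,b',b''\ll E$. Substitute $u=\sin\vartheta$, and use $e^{it\sin\vartheta}=\sum_{\ell\in\bZ}J_\ell(t)e^{i\ell\vartheta}$ together with $J_{-\ell}=(-1)^\ell J_\ell$. This gives
\[
\phi=2\sum_{\ell\ge1\text{ odd}}b_\ell J_\ell,\qquad
b_\ell=\int_{-\pi/2}^{\pi/2}b(\sin\vartheta)\cos\vartheta\,e^{i\ell\vartheta}\d\vartheta.
\]
Two integrations by parts give $b_\ell\ll E\ell^{-2}$, and $b_1=\phi'(0)=0$. The double sum over $q$ and $\ell$ converges absolutely, so \eqref{Pet} completes the proof.
\end{proof}

\subsection{The past and the future of an approximation}

Given $x$ and a reduced fraction $p/q\ne x$, put
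\[
\beta=x-\frac pq,\qquad z_1=-\frac{\bar p}q,\qquad z_2=-\frac{\bar p}q-\frac1{q^2\beta},
\]
where $z_1,z_2\in\bR/\bZ$. If $p'/q'$ is another fraction and $\Delta=qp'-pq'$, then direct calculation gives
\begin{equation}\label{identity}
\Delta z_1\equiv\frac{q'}q,\qquad\Delta z_2\equiv\frac{q'x-p'}{qx-p}\pmod1.
\end{equation}

We weight these data using two functions. The first is
\[
g(v)=\exp(-(\log v)^2)\qquad(0\le\arg v\le\pi).
\]
It is holomorphic in the upper half-plane and positive for $v>0$, and it exceeds $1/2$ on $[1/2,1]$. Together with its derivatives, it decays faster than any power at $0$ and at $\infty$. We set $g(0)=0$.

For the second, let $\sigma\in(0,1)$. Take a bump function supported in $(0,9)$ and equal to $2$ on $[1,8]$. Approximate it to within $\sigma/(1+u^4)$ by a real Schwartz function $\chi_0$ with compactly supported Fourier transform, and put $\chi(u)=u^4\chi_0(u)^2$. Then $\chi\ge0$ everywhere, $\chi\ge1$ on $[1,8]$, and
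\[
\chi(u)\ll_\sigma\min\{u^4,u^{-4}\}\quad(u\in\bR),\qquad
\chi(u)\le\sigma\min\{u^4,u^{-4}\}\quad(u<0).
\]
We require $\tau$ to be so small that $\hat\chi$ is supported on $[-1/\tau,1/\tau]$.

Define a complex measure $\nu=\nu_m$ on $(\bR/\bZ)^2$ by
\[
\nu(f)=\int\sum_{p/q}\chi\Big(\frac\del{q^2\beta}\Big)g\Big(\frac\beta{\beta_m}\Big)f(z_1,z_2)\d\mu(x),
\]
the sum being over all reduced fractions other than $x$. Write $\nu=\nu^++\nu^-$ according to the sign of $\beta$, and note that $\nu^+$ is a positive measure. With $v=\beta/\beta_m$, the argument of $\chi$ is $u=(Q/q)^2/v$, and
\[
\min\{u^4,u^{-4}\}|g(v)|\ll\min\{(Q/q)^8,(q/Q)^8\}\,\Omega(v).
\]
Lemma \ref{single} therefore bounds the total variations:
\begin{equation}\label{mass}
\|\nu^+\|_{\mathrm{TV}}\le C_\sigma\del,\qquad\|\nu^-\|_{\mathrm{TV}}\le C\sigma\del,
\end{equation}
where $C$ is absolute and $C_\sigma$ depends only on $\sigma$.

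\begin{lem}\label{quadrant}
For integers $1\le h_1,h_2\le Q^\eta$, we have $\nu(e(h_1z_1+h_2z_2))\ll Q^{-3\eta}$.
\end{lem}

\begin{proof}
Put $h=h_1+h_2$, and for real $r$ define
\[
X(u)=\chi(\del u)e(-h_2u),\qquad\Theta_r(\beta)=X(r^2/\beta)g(\beta/\beta_m),
\]
with $\Theta_r(0)=0$. We must estimate $\mu(\Phi)$, where
\[
\Phi(x)=\sum_{p/q}e(-h\bar p/q)\Theta_{1/q}(x-p/q).
\]
Applying $(u\,\partial_u)^j$ to $\chi(u)e(-h_2u/\del)$ gives $O_j((h/\del)^j\min\{u^4,u^{-4}\})$. By the decay of $g$, it follows that
\begin{equation}\label{deriv}
\Theta_r^{(j)}(\beta)\ll_j\Big(\frac h{\del\beta_m}\Big)^j\,\frac{\min\{(Qr)^8,(Qr)^{-8}\}}{1+(\beta/\beta_m)^2}\qquad(j\ge0).
\end{equation}
Hence $\Phi$ is smooth and periodic, with $\hat\Phi(\xi)\ll_j(m^4Q^{2+\eta}/|\xi|)^j$. The frequencies $|\xi|>Q^{2+2\eta}$ thus contribute $O(Q^{-1})$ to $\mu(\Phi)$. Moreover,
\[
\hat\Phi(\xi)=\sum_{q\ge1}S(h,\xi;q)I(1/q),\qquad\text{where}\quad I(r)=\int_\bR\Theta_r(\beta)e(-\xi\beta)\d\beta.
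\]

The key observation is that $I$ has small exponential type. We have
\[
X(u)=\int\hat\chi(s)e(-(h_2-\del s)u)\d s,
\]
and $0\le h_2-\del s\le h$ on the support of $\hat\chi$, because $h_1,h_2\ge1$ and $\del\le\tau$. Thus $X$ is entire, bounded in the closed lower half-plane, and $O(e^{2\pi h|u|})$ everywhere. For real $r$, it follows that $\Theta_r$ is holomorphic in the upper half-plane, continuous on its closure, and $O((1+|\beta/\beta_m|)^{-2})$ there. So, for any $Y>0$,
\[
I(r)=\int_{\operatorname{Im}\beta=Y}X(r^2/\beta)g(\beta/\beta_m)e(-\xi\beta)\d\beta.
\]
If $\xi\le0$, then letting $Y\to\infty$ gives $\hat\Phi(\xi)=0$. If $\xi\ge1$, then this formula extends $I$ to an even entire function, independent of $Y$, with
\[
I(r)\ll\exp(2\pi h|r|^2/Y+2\pi\xi Y).
\]
The choice $Y=|r|\sqrt{h/\xi}$ gives $I(r)\ll\exp(4\pi\sqrt{h\xi}\,|r|)$.

Let $1\le\xi\le Q^{2+2\eta}$, and define $\phi$ by $\phi(4\pi\sqrt{h\xi}\,r)=I(r)/r$. Put $t_0=4\pi\sqrt{h\xi}/Q\ll Q^{3\eta/2}$. By \eqref{deriv} with $j=0$,
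\[
\phi(t)\ll Q^{-1}\min\{|t/t_0|^7,|t/t_0|^{-9}\}\qquad(t\in\bR).
\]
Thus $\phi$ satisfies the hypotheses of Lemma \ref{Kloos}, and
\[
\hat\Phi(\xi)\ll d(h)d(\xi)Q^{-1}(t_0+t_0^3)\ll Q^{5\eta-1}.
\]
Summing against $|\hat\mu(\xi)|$ and applying \eqref{eta} finishes the proof.
\end{proof}

\subsection{Nearby scales}

\begin{lem}\label{middle}
There is an absolute choice of $\tau$ for which the following holds. Let $M$ be sufficiently large, and let $J\subseteq\cM\cap[M,(1+\eta/8)M]$ satisfy $\sum_{m\in J}\del_m\le2\tau$. Then
\[
\mu\Big(\bigcup_{m\in J}\cA_m\Big)\ge\frac14\sum_{m\in J}\mu(\cA_m).
\]
\end{lem}

\begin{proof}
For $m\in J$, let $\cA_m^*$ be the set of $x\in\cA_m$ that also lie in $\cA_{m'}\cap\cA_{m''}$ for some $m',m''\in J$ with $m'<m<m''$. No point lies in more than two of the sets $\cA_m\setminus\cA_m^*$, so it suffices to prove that
\begin{equation}\label{goal}
\mu(\cA_m^*)\le\mu(\cA_m)/2.
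\end{equation}

Let $x\in\cA_m\cap\cA_{m'}$, where $m\ne m'\in J$, and let $p/q$ and $p'/q'$ be the fractions given by \eqref{hit}. Put $D=2^{|m-m'|}\le Q^{\eta/8}$. The fractions are distinct, so
\[
1\le|\Delta|<Q_mQ_{m'}\max\{\beta_m,\beta_{m'}\}.
\]
Combining this with \eqref{identity}, we find that
\begin{alignat*}{3}
&1\le|\Delta|<\del_{m'}D,&\qquad&\|\Delta z_1\|\le2/D&\qquad&\text{if }m'<m,\\
&1\le|\Delta|<\del_mD,&&\|\Delta z_2\|\le4\del_{m'}/(\del_mD)&&\text{if }m'>m.
\end{alignat*}
A set $\{z:\|\Delta z\|\le\kap\}$ is a union of $|\Delta|$ arcs of radius $\kap/|\Delta|$. Each of the two conditions therefore confines $z_1$ or $z_2$ to a family of arcs whose radii are at least $\del_{m'}D^{-2}\ge Q^{-\eta/3}$ and have sum at most $4\del_{m'}$. Let $A$ be the union of these arcs over all $m'$. If $x\in\cA_m^*$ then $(z_1,z_2)\in A\times A$, and the weight of $p/q$ in $\nu^+$ exceeds $1/2$. Hence
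\begin{equation}\label{AA}
\mu(\cA_m^*)\le2\nu^+(A\times A).
\end{equation}

Sum $\Omega_{1/r}(z-a)$ over the arcs, where $a$ is the centre and $r$ the radius, and add $\tau$. The result has mean $O(\tau)$, is at least $\tau$ everywhere, and is at least $1$ on $A$. It is the real part of a polynomial
\[
u(z)=\sum_{0\le h\le Q^{\eta/3}}u_he(hz),\qquad u_0>0,\quad u_h\ll\tau.
\]
Put $f=(u/(1+u))^{1/3}$. As functions of $e(z)$, both $u$ and $f$ extend holomorphically to the unit disc, where $\operatorname{Re}u\ge\tau$. Thus $f$ has no negative frequencies, and $f_0:=\hat f(0)\ll\tau^{1/3}$. Moreover,
\[
|f|\le1,\qquad|\arg f|\le\pi/6,\qquad|f|\ge2^{-1/3}\text{ on }A.
\]
In particular, $\operatorname{Re}(f(z_1)f(z_2))$ is non-negative, and is at least $1/4$ on $A\times A$.

As $u^{(j)}\ll_jQ^{2j\eta/3}$ for $j\ge1$, we have $f^{(4)}\ll_\tau Q^{8\eta/3}$, whence $\sum_{h>Q^\eta}|\hat f(h)|\ll_\tau Q^{-\eta/3}$. Lemma \ref{quadrant} and \eqref{mass} now give
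\[
\nu\big((f(z_1)-f_0)(f(z_2)-f_0)\big)\ll_\tau Q^{2\eta-3\eta}+Q^{-\eta/3}=o(\del).
\]
Using \eqref{AA}, and then \eqref{mass} to deal with $\nu^-$ and the terms containing $f_0$, we obtain
\[
\mu(\cA_m^*)\le8\operatorname{Re}\nu^+(f(z_1)f(z_2))\ll\big(\sigma+C_\sigma\tau^{1/3}+o(1)\big)\del,
\]
with an absolute implied constant. Choose $\sigma$ to be a small absolute constant, and then choose $\tau$ small in terms of $\sigma$. Now \eqref{goal} follows from Lemma \ref{single}.
\end{proof}

\section{Completing the proofs}\label{complete}

\subsection{Proof of Theorem \ref{conv}}

Let $\gamma$ be as in Lemma \ref{first}, let $N=2^m$ be large, and consider solutions with $N/2<n\le N$.

For (a), take every $T_j$ equal to $\min\{1/\psi(N/2),N^{(1+\gamma)/k}\}$. Any $\bx$ admitting a solution lies in $\cE_B$, which has measure $O(N\psi(N/2)^k+N^{-\gamma})$.

For (b), put $Y=\min\{1/\psi(N/2),N^{1+\gamma}\}$ and $l=\lfloor\log_2Y\rfloor-k\ge0$. A solution satisfies $\prod_j\|nx_j-y_j\|<1/Y$. Let $i_j\in[0,\infty]$ be the supremum of the integers $i$ with $\|nx_j-y_j\|\le2^{-i}$. Then $\sum_ji_j\ge l$. Decreasing the $i_j$, we see that $\bx\in\cE_B$ for a box whose $T_j$ are powers of two with product $2^l$. There are $O(m^{k-1})$ such boxes, so these $\bx$ have measure $O(m^{k-1}(N\psi(N/2)+N^{-\gamma}))$.

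In each case the bound is summable over $m$, by Cauchy condensation, and the first Borel--Cantelli lemma applies. \qed

\subsection{Proof of Theorem \ref{div}}

For (a), we may replace $\psi$ by $\min\{\psi,1/2\}$, so it suffices to prove the asymptotic formula. Fix $b\in(1,3/2)$, and put
\[
I_l=\bZ\cap[b^l,b^{l+1}),\qquad\psi_l=\psi(\lceil b^l\rceil).
\]
Then $\psi_{l+1}\le\psi(n)\le\psi_l$ on $I_l$. Let $Z_l(\bx)$ count the solutions $n\in I_l$. Take $w^\pm$ as in \eqref{sandwich} and weights $\omega^-\le1_{[1,b)}\le\omega^+$, such that both values of $c$ are within a factor $b$ of $2^k(b-1)$.

For the upper bound, use $w^+,\omega^+$ and the boxes with $N=b^l$ and $T_j=\min\{1/\psi_l,N^{1/k+\eta}\}$. Then $Z_l\le F_{B_l}$ and $b^l\psi_l^k\le V_{B_l}\le b^l\psi_l^k+b^{-k\eta l}$. For the lower bound, use $w^-,\omega^-$ and the boxes with $N=b^l$ and $T_j=1/\psi_{l+1}\ge2$, so that $Z_l\ge F_{B_l}$. Here we omit the inadmissible boxes, for which $\sum V_{B_l}\le\sum b^{-k\eta l}<\infty$.

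Write $\Psi(M)=\sum_{n\le M}\psi(n)^k$. For $M\in I_i$, monotonicity and $\#I_l\sim(b-1)b^l$ give
\begin{align*}
(b-1)\sum_{l\le i}b^l\psi_l^k&\le(b+o(1))\Psi(M),\\
(b-1)\sum_{l<i}b^l\psi_{l+1}^k&\ge(b^{-1}-o(1))\Psi(M).
\end{align*}
Up to $O(1)$, the number of solutions $n\le M$ lies between $\sum_{l<i}Z_l$ and $\sum_{l\le i}Z_l$. By Theorem \ref{LLN}, almost surely every limit point of its ratio to $2^k\Psi(M)$ lies in $[b^{-2},b^2]$. Now let $b\to1$ along a sequence.

For (b), let $N=2^m$, and let $P_m$ be the least power of two with $P_m\ge\max\{N,1/\psi(N)\}$. By Cauchy condensation, $\sum_mm^{k-1}N/P_m=\infty$. This persists if we keep only those large $m$ for which $P_m\le N^{1+\eta}$. For each of these, let $T_1,\dots,T_{k-1}$ range over the powers of two in $[N^{1/k},N^{(1+\eta)/k}]$, and define $T_k$ by $T_1\cdots T_k=P_m$. Then $N^{1/k-\eta}\le T_k\le N^{1/k+\eta}$.

We obtain $\gg m^{k-1}$ admissible boxes for each $m$, and together they form a sparse family with $\sum_BV_B=\infty$. Let $Z_B(\bx)$ count the $n\in[N/2,N]$ with $\|nx_j-y_j\|<1/T_j$ for all $j$. Apply Theorem \ref{LLN}(a) with $w=w^-$ and with $\omega$ supported on $[1/2,1]$, chosen so that $c>0$. Almost surely $\sum_BZ_B=\infty$, so infinitely many $n$ are counted. Each satisfies
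\[
\prod_j\|nx_j-y_j\|<1/P_m\le\psi(N)\le\psi(n),
\]
as required. \qed

\subsection{Proof of Theorem \ref{line}}

Put $\del_m=\min\{\tau,2^m\psi(2^m)\}$ and $\cM=\{m:\del_m\ge m^{-2}\}$. Then $\sum_{m\in\cM}\del_m=\infty$, and every point of $[0,1]$ lying in infinitely many $\cA_m$ belongs to $W_1(\psi)$.

Let $b=1+\eta/8$ and $I_i=\cM\cap[b^i,b^{i+1})$. As $\del_m\le\tau$, we can choose $J_i\subseteq I_i$ such that
\[
\min\Big\{\tau,\sum_{m\in I_i}\del_m\Big\}\le s_i:=\sum_{m\in J_i}\del_m\le2\tau.
\]
Then $\sum_is_i=\infty$. Fix $l\in\bN$ with $b^{l-1}\ge1/\eta$, and restrict $i$ to the large members of a residue class modulo $l$ on which this series diverges. By Lemmas \ref{middle} and \ref{single}, the sets $\cF_i=\bigcup_{m\in J_i}\cA_m$ satisfy
\[
\mu(\cF_i)\asymp s_i,\qquad\mu(\cF_i\cap\cF_j)\ll s_is_j\quad(i\ne j),
\]
with absolute constants. The divergence Borel--Cantelli lemma \cite{KS} gives
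\[
\mu(W_1(\psi))\ge\limsup_{n\to\infty}\frac{(\sum_{i\le n}\mu(\cF_i))^2}{\sum_{i,j\le n}\mu(\cF_i\cap\cF_j)}\ge c_0,
\]
for some absolute $c_0>0$.

If $\Pi$ is a positive trigonometric polynomial, then $\Pi\mu/\mu(\Pi)$ also has Fourier $\ell^1$ dimension exceeding $1/2$. Therefore $\int_{W_1(\psi)}\Pi\d\mu\ge c_0\mu(\Pi)$. Working on $\bR/\bZ$, let $\Pi$ tend in $L^1(\mu)$ to the indicator function of the complement of $W_1(\psi)$. We conclude that this complement is null. \qed

\section{Sharpness}\label{examples}

In this section we prove Theorem \ref{sharp}. In (a) and (b) it suffices to bound the dimension from below, since Theorem \ref{main} then forces equality. We construct measures on $\bR^k/\bZ^k$, identified with $[0,1)^k$.

\subsection{Infinite products}

For a smooth periodic function $f$ and $s>0$, put
\[
\|f\|_{(s)}=\sup_{Y\ge1}Y^{-s}\sum_{|\bxi|\le Y}|\hat f(\bxi)|.
\]

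\begin{lem}\label{product}
Let $0\le\theta<1$. For $i\in\bN$ and large $Q\in\bN$, let $H_{i,Q}\ge0$ be smooth and periodic. Suppose $\|H_{i,Q}-1\|_{(s)}\to0$ as $Q\to\infty$, for each $i$ and each $s>\theta$. Let each $Q_i$ be sufficiently large in terms of its predecessors, and put $\Pi_i=H_{1,Q_1}\cdots H_{i,Q_i}$. Then $1/2\le\lam(\Pi_i)\le3/2$, and $\Pi_i\lam$ converges weakly to a positive multiple of a probability measure $\mu$ with $\dl(\mu)\ge k-\theta$. This measure is supported in every $\operatorname{supp}H_{i,Q_i}$.
\end{lem}

\begin{proof}
For smooth $\Pi$, we have $\|\Pi f\|_{(s)}\le\|f\|_{(s)}\sum_\bxi(1+|\bxi|)^s|\hat\Pi(\bxi)|$. With $\Pi_0=1$, we can therefore ensure that $\|\Pi_i-\Pi_{i-1}\|_{(\theta+1/i)}\le2^{-i-1}$. Then $|\lam(\Pi_i)-1|\le1/2$, every Fourier coefficient of $\Pi_i$ converges, and $\sup_i\|\Pi_i\|_{(s)}<\infty$ for all $s>\theta$. The assertions follow.
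\end{proof}

\subsection{Failure of the convergence theory}

Given $\kap_j$ as in (c), choose $a_j\in[0,1/\kap_j-1]$ with $\sum_ja_j=1$. Let $\varphi\ge0$ be smooth, with integral $1$ and support in $(-1,1)$. For each $j$, put
\[
\del=\frac{Q^{-a_j}}{\log Q},\qquad H_Q(x)=\frac1\del\sum_{p\in\bZ}\varphi\Big(\frac{Qx-p}\del\Big).
\]
Then $\hat H_Q(Qt)=\hat\varphi(\del t)$, and the other coefficients vanish. Thus $\sum_{0<|\xi|\le Y}|\hat H_Q(\xi)|$ is zero for $Y<Q$, and is always
\[
\ll\min\{Y/Q,1/\del\}\le Y^{a_j/(1+a_j)}\log Q.
\]
Apply Lemma \ref{product} on the circle with $\theta=a_j/(1+a_j)$, using the same sequence $(Q_i)$ for all $j$ and arranging that $\sum_i1/\log Q_i<\infty$. We obtain measures $\mu_j$ with $\dl(\mu_j)\ge1/(1+a_j)\ge\kap_j$. Their product $\mu$ is carried by points satisfying
\[
\|Q_ix_j\|<Q_i^{-a_j}/\log Q_i\qquad(i\in\bN,\ j\le k).
\]
Put $\psi(n)=Q_i^{-1}(\log Q_i)^{-k}$ for $Q_{i-1}<n\le Q_i$, where $Q_0=0$. Then $\sum_n\psi(n)(\log n)^{k-1}<\infty$, yet $\mu(W_k^\times(\psi))=1$.

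This proves (c), and (b) is the case $(\kap_1,\dots,\kap_k)=(1/2,1,\dots,1)$. If every $\kap_j$ is $k/(k+1)$, then every $a_j$ is $1/k$ and $\mu(W_k(\psi^{1/k}))=1$. This proves the convergence half of (a).

\subsection{Failure of the divergence theory}

Let $M$ be large in terms of $k$, and let $Q$ be large in terms of $M$. Put $\eps=M^{-2k-2}$ and $\del=(\eps/Q)^{1/k}$. We shall construct a density that gives unusually little mass to the open set
\[
\cU=\Big\{\bx:\max_j\|qx_j\|<\del\text{ for some }1\le q\le Q\Big\}.
\]
Implied constants depend only on $k$, unless indicated. Consider the lattices
\[
\Lambda_\bx=\{((q\bx-\bp)/\del,\ q/Q):(\bp,q)\in\bZ^{k+1}\},
\]
which have covolume $1/\eps$. Fix a smooth even function $\varphi$ with $1_{[-1,1]^{k+1}}\le\varphi\le1_{[-2,2]^{k+1}}$, and for $R\in\{1,M\}$ put
\[
S_R(\bx)=\frac12\sum_{\bv\in\Lambda_\bx\text{ primitive}}\varphi(\bv/R).
\]
Vectors with $q=0$ do not contribute, so $\lam(S_R)\ll R^{k+1}\eps$. Also $S_1\ge1$ on $\cU$.

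\begin{lem}\label{Siegel}
The following hold, where $C$ depends only on $k$.
\begin{enumerate}[(a)]
\item $H:=1-S_1+CM^{-2}S_M$ is non-negative.
\item If $s>k/(k+1)$, then $\|S_R-\lam(S_R)\|_{(s)}\to0$ as $Q\to\infty$.
\item If $\Pi\ge0$ is smooth and periodic, then
\[
\limsup_{Q\to\infty}\int_\cU\Pi H\d\lam\ll M^{-2}\eps\lam(\Pi).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose $S_1(\bx)>1$. The points of $\Lambda_\bx$ in $[-2,2]^{k+1}$ then span a subspace of dimension $r\ge2$. Let $\bb_1,\dots,\bb_r$ be a Minkowski-reduced basis of the intersection of this subspace with $\Lambda_\bx$, so that $|\bb_i|\ll1$ and $|\sum a_i\bb_i|\asymp\max|a_i||\bb_i|$. Then $S_1\ll\prod_i|\bb_i|^{-1}$. The vectors with $1\le a_i\le M/(r|\bb_i|)$ lie in $[-M,M]^{k+1}$, and the proportion of them that are not primitive is at most $\sum_{p\text{ prime}}p^{-2}<1/2$. Hence $S_M\gg M^2\prod_i|\bb_i|^{-1}\gg M^2S_1$.

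(b) By M\"obius inversion, $S_R$ is a combination, with coefficients in $\{0,\pm1\}$, of the functions
\[
\sum_{\bp\in\bZ^k}\varphi\Big(\frac{l(q\bx-\bp)}{R\del},\frac{lq}{RQ}\Big)\qquad(l,q\in\bN,\ lq\le2RQ).
\]
Such a function has frequencies $q\bt$, with coefficients $O_M((\del/l)^k(1+\del|\bt|/l)^{-k-1})$. The sum of their absolute values over $0<|q\bt|\le Y$ is $O_M(\min\{1,\del Y/(lq)\})$. We may assume that $s\le1$, and then
\[
\sum_{0<|\bxi|\le Y}|\hat S_R(\bxi)|\ll_M\min\{Q,\del Y\}(\log Q)^2\le Y^sQ^{1-s(k+1)/k}(\log Q)^2.
\]

(c) Put $E=\max\{S_M-1,0\}$. This is at most the number of pairs of distinct points $\bp/q,\bp'/q'$ with $1\le q\le q'\le2MQ$ and $|q\bx-\bp|,|q'\bx-\bp'|\le2M\del$. We use the standard overlap count. Fix $q,q'$, and put $a=\gcd(q,q')$. The vector $q'\bp-q\bp'$ is a non-zero element of $a\bZ^k$ of norm at most $4M\del q'$, so it takes $O((M\del q'/a)^k)$ values. Each value arises from $a^k$ pairs, up to a common integer translation, and each pair confines $\bx$ to a set of measure $O((M\del/q')^k)$. Therefore
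\[
\lam(E)\ll(MQ)^2(M\del)^{2k}=M^{2k+2}\eps^2=\eps.
\]

We now use the equidistribution of expanding horospheres \cite[\S2]{KM}: for any bounded continuous function $\Phi$ on the space of lattices of covolume $1/\eps$, we have
\[
\int_{[0,1]^k}\Pi(\bx)\Phi(\Lambda_\bx)\d\bx\to\lam(\Pi)\int\Phi\qquad(Q\to\infty),
\]
the last integral being against Haar probability measure. It shows that $\lam(\Pi f)-\lam(\Pi)\lam(f)\to0$ for $f=\min\{S_M,1\}$. The same is true for $f=S_1$ and $f=S_M$, by (b), and hence for $f=E=S_M-\min\{S_M,1\}$. Thus
\[
\limsup_{Q\to\infty}\lam(\Pi(S_1+E))\ll\eps\lam(\Pi).
\]
On $\cU$ we have $S_1\ge1$, so $H\le CM^{-2}S_M\le CM^{-2}(S_1+E)$ there. This proves (c).
\end{proof}

Take $\eps_i=1/(i+i_0)$, with $i_0$ large, and $M_i=\eps_i^{-1/(2k+2)}$. The corresponding functions $H$ have $\lam(H)\ge1/2$, so Lemma \ref{product} applies to $H_{i,Q}=H/\lam(H)$ with $\theta=k/(k+1)$. Let $\cU_i$ be the set $\cU$ for the parameters $M_i,Q_i$. By Lemma \ref{Siegel}(c), we may choose $Q_i\ge2Q_{i-1}$ so large that
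\[
\int_{\cU_i}\Pi_i\d\lam\ll\eps_i^{1+1/(k+1)}.
\]
As $Q\to\infty$, the measure $\Pi_{i-1}H_{i,Q}\lam$ tends weakly to $\Pi_{i-1}\lam$, and each earlier set $\cU_l$ has null boundary. So we may also ensure that $|\int_{\cU_l}(\Pi_i-\Pi_{i-1})\d\lam|\le2^{-i}$ for all $l<i$.

The limiting probability measure has $\dl(\mu)\ge k^2/(k+1)$. Since $\cU_i$ is open,
\[
\mu(\cU_i)\ll\eps_i^{1+1/(k+1)}+2^{-i},
\]
which is summable. Define $\psi(n)=(\eps_i/Q_i)^{1/k}$ for $Q_{i-1}<n\le Q_i$. Then $\psi$ is non-increasing and $\sum_n\psi(n)^k\ge\sum_i\eps_i/2=\infty$. However, $W_k(\psi)\subseteq\limsup_i\cU_i$, so $\mu(W_k(\psi))=0$. This completes the proof of Theorem \ref{sharp}. \qed

\end{document}
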